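# The Choi–Lam–Reznick bound on the number of squares is asymptotically sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p(n,2d)$ be the least $p$ such that every sum of squares of real forms of degree $d$ in $n$ variables is a sum of $p$ squares. We prove that
$$p(n,2d)\sim\sqrt{2\tbinom{n+2d-1}{2d}},$$
both when $n\ge4$ is fixed and $d\to\infty$, and when $d$ is fixed and $n\to\infty$. The first result extends to every irreducible real projective variety of dimension at least three with dense real points. The second extends to multihomogeneous forms, including biquadratic forms.

## 1. Introduction

Let $V$ be a finite-dimensional subspace of a commutative $\mathbb R$-algebra, and let $V^2$ be the span of the products of two elements of $V$. The *Pythagoras number* $\operatorname{py}(V)$ is the least $p$ such that every sum of squares of elements of $V$ is a sum of $p$ such squares. Equivalently, every nonempty Gram spectrahedron relative to $V$ contains a point of rank at most $p$.

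A face of a Gram spectrahedron with associated subspace $U\subseteq V$ has dimension $\binom{\dim U+1}{2}-\dim U^2$. This formula underlies the work of Scheiderer [S2] and Mayer [M] on binary forms. Applied to an extreme point, it gives the bound of Choi, Lam and Reznick [CLR], which is the Barvinok–Pataki bound in this setting:
$$\binom{\operatorname{py}(V)+1}{2}\le \dim V^2,\qquad\text{hence}\qquad \operatorname{py}(V)\le\sqrt{2\dim V^2}.\tag{1}$$
This paper determines how close (1) is to the truth.

### Previous results

*At most three variables.* Here (1) is far from sharp. One has $p(2,2d)=2$, and Hilbert proved $p(3,4)=3$. Work of Leep and Scheiderer gives $p(3,2d)\in\{d+1,d+2\}$; see [S1]. Following [BDS], the recent preprint [Z] proves $p(3,2d)=d+1$ for all $d\ge2$.

*Fixed $n\ge4$ and $d\to\infty$.* **Assuming a conjecture of Iarrobino and Kanev**, Scheiderer [S1, §3] proved the lower bound in
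$$\sqrt{\frac{2^n-2n}{(n-1)!}}-o(1)\ \le\ \frac{p(n,2d)}{d^{(n-1)/2}}\ \le\ \sqrt{\frac{2^n}{(n-1)!}}+o(1).$$
His method, developed further as quadratic persistence in [BSSV], uses forms vanishing at general real points. Laplagne [L] improved its result by one in the case $(n,2d)=(5,4)$. To my knowledge, the best unconditional lower bounds grew only linearly in $d$.

*Fixed degree and $n\to\infty$.* The order of $p(n,2d)$ is $n^d$ by [CLR, Theorem 6.4], with different constants in the upper and lower bounds. For biquadratic forms in $n+n$ variables, Blekherman, Dunbar and Zhou [BDZ, Theorem 1.3] place the Pythagoras number between $(1-1/\sqrt2-o(1))n^2$ and $(1/\sqrt2+o(1))n^2$.

### New results

**Theorem A.** *Let $X$ be an irreducible real projective variety of dimension $D\ge3$ whose real points are Zariski dense. Let $R$ be its homogeneous coordinate ring. As $d\to\infty$,*
$$\operatorname{py}(R_d)\sim\sqrt{2\dim R_{2d}}\sim\sqrt{\frac{2^{D+1}\deg X}{D!}}\;d^{D/2}.$$
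*In particular, for every $n\ge4$,*
$$p(n,2d)\sim\sqrt{\frac{2^n}{(n-1)!}}\;d^{(n-1)/2}.$$

This is unconditional, and the constant is strictly larger than the one obtained from the Iarrobino–Kanev conjecture. The cases of $\mathbb P^1$ and $\mathbb P^2$ show that the hypothesis $D\ge3$ cannot be dropped.

**Theorem B.** *Fix positive integers $d_1,\dots,d_b$. Let $V$ be the space of real forms of multidegree $(d_1,\dots,d_b)$ in $b$ families of $n_1,\dots,n_b$ variables. As $\min n_i\to\infty$,*
$$\operatorname{py}(V)\sim\sqrt{2\dim V^2}.$$
*In particular, $p(n,2d)\sim\sqrt{2/(2d)!}\;n^d$ for fixed $d$, and the Pythagoras number of biquadratic forms in $m+n$ variables is asymptotic to $mn/\sqrt2$.*

By [S1, §2] and [FOS], every integer $r$ with $2^{n-1}\le r\le p(n,2d)$ is the minimal number of squares on a nonempty open set of forms. Theorem A therefore gives the following.

**Corollary.** *Fix $n\ge4$ and $\varepsilon>0$, and let $d$ be large. For every integer $r$ with $2^{n-1}\le r\le(1-\varepsilon)\sqrt{2\binom{n+2d-1}{2d}}$, there is a nonempty open set of forms of degree $2d$ whose Gram spectrahedra have minimum rank exactly $r$.*

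We do not determine exact values, and we do not treat the regime where $n$ and $d$ grow together.

### Method

For Theorem A we degenerate the space of polynomials into many boxes of monomials, joined by a thin region that behaves like a graph. In dimension at least three, this region has room for disjoint wires that identify coordinates in different boxes. Bessel's inequality then produces a face on which almost all Gram entries are determined.

Contracting wires is the idea behind the minor monotonicity of the Gram dimension of graphs [LV]. The role of dimension three parallels Colin de Verdière's construction of multiple eigenvalues [CdV].

Theorem B uses forms with prescribed real zeros, as in [S1]. Free probability supplies the required independence of products.

## 2. Systems of quadratic forms

Let $H$ be a linear space of quadratic forms on a finite-dimensional real vector space $V$. Define $\operatorname{py}(V,H)$ to be the least $p$ with the following property: for every finite list $v_1,\dots,v_s\in V$ there are $w_1,\dots,w_p\in V$ with
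$$\sum_i h(v_i)=\sum_i h(w_i)\qquad\text{for all }h\in H.\tag{2}$$
If $V$ lies in an algebra, let $H(V)=\{v\mapsto\lambda(v^2):\lambda\in(V^2)^*\}$. Then $\dim H(V)=\dim V^2$ and $\operatorname{py}(V)=\operatorname{py}(V,H(V))$.

**Lemma 1.**

(a) *If $H'\subseteq H$, then $\operatorname{py}(V,H')\le\operatorname{py}(V,H)$.*

(b) *If $W$ is the kernel of a positive semidefinite form in $H$, then $\operatorname{py}(W,H|_W)\le\operatorname{py}(V,H)$.*

(c) *Let $g_t\in GL(V)$ for $t>0$. Suppose that $H_0$ contains a positive definite form and is spanned by limits $\lim_{t\to0}h_t\circ g_t$ with $h_t\in H$. Then $\operatorname{py}(V,H_0)\le\operatorname{py}(V,H)$.*

(d) *If $\dim V=k$ and $H$ has codimension $c$ in the space of all quadratic forms on $V$, then $\operatorname{py}(V,H)\ge k-\sqrt{2c}$.*

*Proof.* Part (a) is immediate. For (b), if all $v_i$ lie in $W$, then (2) for the semidefinite form forces all $w_i$ to lie in $W$.

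Put $p=\operatorname{py}(V,H)$. For (c), fix the $v_i$ and choose $w_1(t),\dots,w_p(t)$ satisfying (2) for the isomorphic system $H\circ g_t$. These systems contain forms converging to a positive definite form, so the $w_i(t)$ stay bounded as $t\to0$. A subsequential limit satisfies (2) for $H_0$.

For (d), the positive semidefinite tensors in $\operatorname{Sym}^2V$ of rank at most $p$ form a semialgebraic set of dimension $\binom{k+1}2-\binom{k-p+1}2$. Its image in $H^*$ equals the image of the whole semidefinite cone, which has nonempty interior. Hence $\binom{k-p+1}2\le c$. ∎

For a finite set $A\subset\mathbb Z^D$, we write $H(A)$ and $\operatorname{py}(A)$ for these objects applied to the span of the monomials $x^\alpha$, $\alpha\in A$. In terms of the coefficients $c_\alpha$, the space $H(A)$ is spanned by the forms
$$h_\gamma=\sum_{\alpha,\beta\in A,\ \alpha+\beta=\gamma}c_\alpha c_\beta .$$
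It contains the positive definite form $f\mapsto\int_{[1,2]^D}f^2$.

## 3. The main construction

### 3.1. One variable

For $m\ge2$, let $P_m=\mathbb R[x]_{\le m}$. We use the coordinates
$$z_i(f)=f(i)\quad(0\le i<m),\qquad z_m(f)=\text{coefficient of }x^m\text{ in }f.$$
Let $L_0,\dots,L_m$ be the dual basis. Thus $L_0,\dots,L_{m-1}$ are the Lagrange polynomials of degree $m-1$, and $L_m=x(x-1)\cdots(x-m+1)$. Put
$$P^\circ=\operatorname{span}(L_1,\dots,L_{m-1})=\ker z_0\cap\ker z_m.$$

**Lemma 2.**

(a) *$H(P_m)$ contains every $z_i^2$. For each $i\ge1$, it contains a form $z_0z_i+Q_i(z_1,\dots,z_m)$.*

(b) *$H(P_m)$ contains a positive definite form $\|\cdot\|^2$ such that $L_1,\dots,L_{m-1}$ are orthonormal and, with $\Pi=(P^\circ)^\perp$, the multiplication map $\Pi\otimes P^\circ\to P_{2m}$ is injective.*

*Proof.* (a) The number $z_i(f)^2$ is a value or a coefficient of $f^2$. The products $L_0L_l$ for $0\le l\le m$ are linearly independent. Choose $\lambda$ with $\lambda(L_0L_l)=\delta_{il}/2$. Then $\lambda(f^2)$ has the required shape.

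(b) For small $\eta>0$, the formula
$$\langle f,g\rangle=\sum_{i=0}^m z_i(f)z_i(g)+\eta\,(fg)'(0)$$
defines an inner product. It is a linear functional of $fg$. Its last term vanishes when $f(0)=g(0)=0$, which gives the orthonormality. The space $\Pi$ is spanned by $L_m$ and
$$u=L_0-\eta\sum_{i=1}^{m-1}L_i'(0)L_i.$$
Each $L_i'(0)$ here is nonzero, so $u$ vanishes at none of $0,\dots,m-1$. Thus $u$ and $L_m$ are coprime. If $uf+L_mg=0$ with $f,g\in P^\circ$, then $L_m$ divides $f$. Since $\deg f<m$, we get $f=g=0$. ∎

We fix these inner products. Note that $(z_0,z_m):\Pi\to\mathbb R^2$ is an isomorphism.

We regard $P_{m_1}\otimes\dots\otimes P_{m_D}$ as a space of polynomials in $D$ variables. Identifying quadratic forms with symmetric bilinear forms, a tensor product of elements of the spaces $H(P_{m_j})$ belongs to $H(\bigotimes_j P_{m_j})$.

### 3.2. Cells and blocks

Fix $D\ge3$. Let $r$ be a large integer and put $G=\lceil r^{8/5}\rceil$. In each coordinate direction we partition $\mathbb Z$ into disjoint sets of consecutive integers, called *intervals*. An interval consists of two endpoints and its interior points. The partition is periodic, with a period starting at $0$. Each period consists, in order, of:

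1. a *wiring interval* with $G$ interior points;
2. in directions $1$ and $2$, one *working interval* with $2r^2$ interior points; in directions $j\ge3$, instead, $r$ working intervals with $2r$ interior points each;
3. a second wiring interval with $G$ interior points.

A *block* is a product of $D$ periods. All its side lengths are $(2+o(1))r^2$. A *cell* is a product of $D$ intervals. It is a *working cell* if all its factors are working intervals. A family of blocks is *face-connected* if it is connected under adjacency across facets.

**Proposition 3.** *Fix $q>1$ with $q\equiv1\pmod{2^D}$, and let $r$ be sufficiently large in terms of $D$ and $q$. Suppose that a finite set $A\subset\mathbb Z^D$ contains a face-connected union $\Omega$ of at least $\binom q2$ blocks. Then*
$$\operatorname{py}(A)\ge(q-\sqrt{2q})\,(2r)^D.$$

The rest of this section proves the proposition.

### 3.3. Degeneration

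Shifting exponents identifies the span $V_\sigma$ of the monomials of a cell $\sigma$ with a tensor product of spaces $P_m$. The tensor products of the coordinates in §3.1 give coordinates $z_\alpha$, $\alpha\in\sigma$, on $V_\sigma$. These identify $\bigoplus_{\sigma\subseteq\Omega}V_\sigma$ with $\mathbb R^\Omega$.

In direction $j$, define a tree $T_j$ on $\mathbb Z$ as follows. Join the left endpoint of each interval to all its other points, and join its right endpoint to the left endpoint of the next interval. We call edges of the second kind *links*. **Every interior point of an interval is a leaf of $T_j$.**

Define a graph $\Gamma$ on $\Omega$. Two points $\alpha,\beta$ are adjacent if they differ in exactly one coordinate $j$, the pair $\alpha_j\beta_j$ is an edge of $T_j$, and they do not lie in the same working cell.

Let $\mathcal H$ be the space of quadratic forms on $\mathbb R^\Omega$ spanned by

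- the squares $z_\alpha^2$ for $\alpha\in\Omega$;
- the products $z_\alpha z_\beta$ for the edges $\alpha\beta$ of $\Gamma$;
- the spaces $H(V_\sigma)$ for the working cells $\sigma\subset\Omega$.

**Lemma 4.** $\operatorname{py}(\mathbb R^\Omega,\mathcal H)\le\operatorname{py}(A)$.

*Proof.* Choose convex piecewise linear functions $\nu_j:\mathbb R\to\mathbb R$ whose maximal domains of linearity are the convex hulls of the intervals and of the links. Put $\nu(\alpha)=\sum_j\nu_j(\alpha_j)$.

Substitute $t^{\nu(\alpha)}c_\alpha$ for $c_\alpha$ in $t^{-2\nu(\gamma/2)}h_\gamma$, and let $t\to0$. The term $c_\alpha c_\beta$ survives exactly when $\nu$ is affine on the segment $[\alpha,\beta]$, and the other terms tend to zero. If $Q$ is a product of intervals and links and $\gamma/2\in\operatorname{conv}Q$, the surviving pairs are exactly those in $Q\cap A$. So the span $H_0$ of these limits contains $H(Q\cap A)$ for every such $Q$.

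The sets $\sigma\cap A$ partition $A$, and each $H(\sigma\cap A)$ contains a form that is positive definite in its own variables. Summing over all cells gives a positive definite form in $H_0$. Summing over the cells outside $\Omega$ gives a semidefinite form with kernel $\mathbb R^\Omega$. By Lemma 1(b,c), the restriction $H_1$ of $H_0$ to $\mathbb R^\Omega$ satisfies $\operatorname{py}(\mathbb R^\Omega,H_1)\le\operatorname{py}(A)$.

The space $H_1$ contains $H(V_\sigma)$ for every cell $\sigma\subset\Omega$, and hence every $z_\alpha^2$. For a link $\{b,b+1\}$, the space $H(\{b,b+1\})$ contains $c_bc_{b+1}$. The coefficients $c_b$ and $c_{b+1}$ are the coordinates $z_m$ and $z_0$ of the two intervals concerned. Tensoring with squares of coordinates in the other directions shows that $z_\alpha z_\beta\in H_1$ for every edge of $\Gamma$ coming from a link.

Any other edge $\alpha\beta$ lies in a non-working cell. Say it has direction $j$ and $\alpha_j$ is the left endpoint. By Lemma 2(a), $H_1$ contains a form $z_\alpha z_\beta+Q'$, where $Q'$ involves only points of this cell that differ from $\alpha$ exactly in coordinate $j$.

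For a point $\gamma$ of a non-working cell, let $w(\gamma)$ be the number of its coordinates that are left endpoints. Put $w=0$ on working cells. Substitute $t^{-w(\gamma)}z_\gamma$ for every $z_\gamma$. Up to a scalar, the form above becomes $z_\alpha z_\beta+tQ'$. The other generators of $\mathcal H$ are preserved up to scalars. Lemma 1(c) finishes the proof. ∎

### 3.4. Ports and labels

A point $\alpha$ of a working cell is a

- *port of type 1* if $\alpha_1$ is an endpoint and $\alpha_2,\dots,\alpha_D$ are interior points;
- *port of type 2* if $\alpha_1$ is an interior point and $\alpha_2,\dots,\alpha_D$ are endpoints.

The working cells of a block are translates of one another. A *terminal of type 1* consists of a type 1 port together with the corresponding ports in all other working cells of its block. A *terminal of type 2* is a single type 2 port. Each block has exactly
$$a:=2\cdot2r^2\cdot(2r)^{D-2}=(2r)^D$$
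terminals of each type.

Put $C=2^{D-1}$, and divide $\{0,\dots,a-1\}$ into *runs* of $C$ consecutive integers. Number the terminals of each type by $0,\dots,a-1$, in the same way in all blocks, subject to two conditions:

- two type 1 terminals that differ only in the first coordinate lie in the same run;
- the $C$ type 2 ports of a cell with a given first coordinate form a run.

Let $\epsilon_i(u)\in\{\pm1\}$ be the entry in position $(i\bmod C,\ u\bmod C)$ of a $C\times C$ Hadamard matrix. Since $C$ divides $(q-1)/2$,
$$\sum_{i=1}^{(q-1)/2}\epsilon_i(u)\epsilon_i(u')=0\qquad\text{for distinct }u,u'\text{ in the same run}.\tag{3}$$

Choose distinct blocks $B(g,i)\subseteq\Omega$ for $g\in\mathbb Z/q$ and $1\le i\le(q-1)/2$. Call their working cells *active*. In $B(g,i)$, give

- the type 1 terminal numbered $u$ the *label* $(g,u)$ and the *sign* $\epsilon_i(u)$;
- the type 2 terminal numbered $u$ the label $(g+i,u)$ and the sign $\epsilon_i(u)$.

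Ports inherit the label and sign of their terminal. There are $k:=qa$ labels, each carried by $q-1$ terminals. Every two-element subset of $\mathbb Z/q$ occurs exactly once as $\{g,g+i\}$.

### 3.5. Wiring

**Lemma 5.** *For large $r$ there are pairwise disjoint nonempty connected vertex sets $N_e$ in $\Gamma$, one for each label $e$, that avoid all working cells and such that every port labelled $e$ has a neighbour in $N_e$.*

*Proof.* Call the interior points of wiring intervals *tracks*, and number them $1,\dots,G$ within each wiring interval. Each label $e$ will receive an *address* $\phi=\phi(e)\in\{1,\dots,G\}^D$.

*Skeletons.* The skeleton of $e$ consists of the points $\alpha\in\Omega$ such that at most one coordinate is not a track, and every coordinate $\alpha_j$ that is a track has number $\phi_j$. It avoids the working cells.

The skeleton is connected. Indeed, deleting tracks from $T_j$ only removes leaves. So within a block every skeleton point is joined, along a coordinate line, to one of the $2^D$ skeleton points all of whose coordinates are tracks. These $2^D$ points are joined to each other in the same way, and the lines continue into adjacent blocks.

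Two skeletons are disjoint if their addresses differ in at least two positions.

*Access paths.* Let $\alpha$ be a port of type $\kappa\in\{1,2\}$ with label $e$. First move coordinate $\kappa$ to track $\phi_\kappa$ of the wiring interval adjacent to $\alpha_\kappa$. Then, for $j=3,\dots,D$ in turn, move coordinate $j$ to track $\phi_j$ of the first wiring interval in its period. Each move follows the unique path in the relevant tree, and so meets no track before its end.

The resulting path stays in the block of $\alpha$. After its first step, coordinate $\kappa$ lies in a wiring interval, so it is a path in $\Gamma$ that meets no further point of a working cell. It ends in the skeleton of $e$. Let $N_e$ be the union of the skeleton and all these paths, with the ports removed.

Let $\beta$ be a point of such a path other than its first and last. Then $\beta_\kappa$ lies in a wiring interval and $\beta_{3-\kappa}$ lies in a working interval, so $\beta$ determines $\kappa$. Let $j$ be the first index in the list $\kappa,3,\dots,D$ for which $\beta_j$ is not a track. Since $\beta_{3-\kappa}$ is not a track either, $\beta$ lies in no skeleton.

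If $j=\kappa$, then $\beta$ determines $\alpha$. If $j\ge3$, then $\beta$ determines the block, the coordinates $\alpha_1,\alpha_2,\alpha_{j+1},\dots,\alpha_D$, and the $j-2$ address entries $\phi_\kappa,\phi_3,\dots,\phi_{j-1}$.

For $3\le j\le D$, call two terminals *$j$-close* if they have the same type, lie in the same block, and contain ports that agree outside coordinates $3,\dots,j$. A terminal is $j$-close to at most $(2r)^{j-2}$ terminals. We have shown that the sets $N_e$ are disjoint provided that, for any two distinct labels:

1. their addresses differ in at least two positions;
2. if they carry $j$-close terminals of type $\kappa$, their addresses differ in at least one of the positions $\kappa,3,\dots,j-1$.

*Choice of addresses.* Choose the addresses one at a time. At each step, the proportion of addresses excluded by the earlier choices is at most
$$\frac{Dq(2r)^D}{G^{D-1}}+q\sum_{j=3}^D\Big(\frac{2r}{G}\Big)^{j-2}
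=O\big(r^{(8-3D)/5}\big)+O\big(r^{-3/5}\big).$$
Since $D\ge3$, this is less than $1$ for large $r$. ∎

### 3.6. The face

Let $W_1\subseteq\mathbb R^\Omega$ be the subspace defined by the following conditions.

1. On each $N_e$, the function $z$ is constant. Call its value $y_e$.
2. At a port with label $e$ and sign $\epsilon$, its value is $\epsilon y_e$.
3. It vanishes at all points lying in no active cell and in no $N_e$.
4. In each active cell, it vanishes at the points that are not ports and whose first coordinate is an endpoint.

By Lemma 5, $W_1$ is cut out by equations $z_\alpha=0$, together with equations $z_\alpha\pm z_\beta=0$ along edges of $\Gamma$. The sum of the squares of these linear forms belongs to $\mathcal H$. So Lemma 1(b) applies to $W_1$.

For an active cell $\sigma$, give $V_\sigma$ the tensor product of the inner products from Lemma 2. Its squared norm belongs to $\mathcal H$. Consider the orthogonal subspaces
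$$U_1=\Pi\otimes P^\circ\otimes\dots\otimes P^\circ,\qquad
U_2=P^\circ\otimes\Pi\otimes\dots\otimes\Pi .$$
The coordinates $z_\alpha$ at the ports of type $\kappa$ form a coordinate system on $U_\kappa$. Elements of $U_1$ vanish at $\alpha$ whenever one of $\alpha_2,\dots,\alpha_D$ is an endpoint. Elements of $U_2$ vanish at $\alpha$ whenever $\alpha_1$ is an endpoint.

For $z\in W_1$, let $f_\sigma\in V_\sigma$ be its component in $\sigma$. Let $f_{\sigma,\kappa}\in U_\kappa$ agree with $f_\sigma$ at the ports of type $\kappa$, and put
$$\rho_\sigma=f_\sigma-f_{\sigma,1}-f_{\sigma,2}.$$
By condition 4, $\rho_\sigma$ vanishes wherever $\alpha_1$ is an endpoint. It is therefore a sum of tensors with first factor in $P^\circ$, so it is orthogonal to $U_1$. It also vanishes wherever all of $\alpha_2,\dots,\alpha_D$ are endpoints. It is therefore a sum of tensors with a factor in $P^\circ$ in some position $j\ge2$, so it is orthogonal to $U_2$. Thus
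$$\|\rho_\sigma\|^2=\|f_\sigma\|^2-\|f_{\sigma,1}\|^2-\|f_{\sigma,2}\|^2.\tag{4}$$

Sum $\|f_{\sigma,\kappa}\|^2$ over the working cells of one chosen block. The result is a quadratic form $F_\kappa$ in the $a$ values at the terminals of type $\kappa$, and $F_\kappa$ is the same for all blocks. Since the basis $L_1,\dots,L_{m-1}$ of each factor $P^\circ$ is orthonormal, $F_\kappa$ has mixed terms only within runs. Hence, by (3), each form
$$\sum_{i=1}^{(q-1)/2}F_\kappa\big((\epsilon_i(u)\,y_{g,u})_u\big)\qquad(g\in\mathbb Z/q,\ \kappa=1,2)$$
is diagonal. The sum of all these forms is $\sum_\sigma(\|f_{\sigma,1}\|^2+\|f_{\sigma,2}\|^2)$, taken over the active cells. So (4) gives constants $b_e$ such that, on $W_1$,
$$\sum_{\sigma\text{ active}}\|\rho_\sigma\|^2=\sum_{\sigma\text{ active}}\|f_\sigma\|^2-\sum_e b_e\,y_e^2.\tag{5}$$
The left side is positive semidefinite, and the right side belongs to $\mathcal H|_{W_1}$. Let $W\subseteq W_1$ be the kernel of this form. Lemmas 1(b) and 4 give
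$$\operatorname{py}(W,\mathcal H|_W)\le\operatorname{py}(A).$$

The $y_e$ form a coordinate system on $W$. Indeed, arbitrary values of the $y_e$ prescribe all port values, and $f_\sigma=f_{\sigma,1}+f_{\sigma,2}$ is then the unique choice with $\rho_\sigma=0$. This choice has the prescribed port values and satisfies condition 4. Thus $\dim W=k=qa$.

Finally, let $\sigma$ be a working cell of $B(g,i)$. For every functional $\lambda$ on $V_\sigma^2$, the space $\mathcal H|_W$ contains
$$\lambda(f_\sigma^2)=\lambda(f_{\sigma,1}^2)+2\lambda(f_{\sigma,1}f_{\sigma,2})+\lambda(f_{\sigma,2}^2).$$
The first term involves only the variables $y_{g,\bullet}$, and the last only the variables $y_{g+i,\bullet}$. The multiplication map $U_1\otimes U_2\to V_\sigma^2$ is a tensor product of injective maps, by Lemma 2(b). So the middle term can be any bilinear form in the type 1 and type 2 port values of $\sigma$.

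Every type 1 terminal of the block meets $\sigma$, and every type 2 terminal lies in some working cell of the block. Consequently, every product $y_{g,u}y_{g',u'}$ with $g\ne g'$ lies in $\mathcal H|_W$ modulo sums of forms that each involve a single family $y_{g'',\bullet}$. The codimension of $\mathcal H|_W$ is therefore at most $q\binom{a+1}2\le qa^2$.

Lemma 1(d) gives $\operatorname{py}(A)\ge qa-\sqrt{2q}\,a$. This proves Proposition 3. ∎

## 4. Proof of Theorem A

**Proposition 6.** *Let $D\ge3$, and let $\Delta\subseteq\mathbb R^D$ be convex with nonempty interior. Let $A_d\subset\mathbb Z^D$ be finite sets such that, for every compact $K\subset\operatorname{int}\Delta$, we have $dK\cap\mathbb Z^D\subseteq A_d$ for all large $d$. Then*
$$\liminf_{d\to\infty}\frac{\operatorname{py}(A_d)^2}{d^D}\ge2^{D+1}\operatorname{vol}\Delta.$$

*Proof.* Let $K\subset\operatorname{int}\Delta$ be a convex body. For small $\delta>0$, take the closed cubes of the grid $\delta\mathbb Z^D$ whose interiors meet $\operatorname{int}K$. They form a face-connected family inside $\operatorname{int}\Delta$, and their number $M$ is at least $\delta^{-D}\operatorname{vol}K$. Let $q$ be the largest integer with $q\equiv1\pmod{2^D}$ and $\binom q2\le M$.

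Put $r=\lfloor\sqrt{\delta d/2}\rfloor$. As $d\to\infty$, the corresponding $M$ blocks, scaled by $1/d$, converge to these cubes. They therefore lie in $A_d$ for large $d$. Proposition 3 gives
$$\liminf_{d\to\infty}\frac{\operatorname{py}(A_d)^2}{d^D}\ge(q-\sqrt{2q})^2(2\delta)^D.$$
As $\delta\to0$ we have $(q-\sqrt{2q})^2\sim2M$. So the limit inferior is at least $2^{D+1}\operatorname{vol}K$. Now exhaust $\Delta$ by such bodies $K$. ∎

Take $\Delta$ to be the standard simplex of dimension $D=n-1$, which has volume $1/(n-1)!$. Proposition 6 and (1) prove Theorem A for forms.

For general $X$, choose a smooth real point, local parameters $x_1,\dots,x_D$ there, and a real linear form $\ell$ not vanishing there. The maps $f\mapsto f/\ell^d$ embed the spaces $R_d$ in $\mathbb R[[x_1,\dots,x_D]]$, compatibly with products.

Choose $\omega\in\mathbb R_{>0}^D$ with rationally independent entries. For a nonzero power series $f$, let $v(f)$ be the exponent in its support that minimizes $\omega\cdot\alpha$. Put $A_d=v(R_d\setminus\{0\})$. Then $R_d$ has a basis
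$$f_\alpha=x^\alpha+(\text{terms of larger weight}),\qquad\alpha\in A_d.$$

Let $\lambda_\gamma$ extract the coefficient of $x^\gamma$. We have $\lambda_\gamma(f_\alpha f_\beta)=0$ when $\omega\cdot(\alpha+\beta)>\omega\cdot\gamma$, and $\lambda_\gamma(f_\alpha f_\beta)=1$ when $\alpha+\beta=\gamma$. Hence
$$\lim_{t\to0}\ t^{\omega\cdot\gamma}\,\lambda_\gamma\Big(\big(\textstyle\sum_\alpha t^{-\omega\cdot\alpha}c_\alpha f_\alpha\big)^2\Big)=h_\gamma .$$
By Lemma 1(c), $\operatorname{py}(A_d)\le\operatorname{py}(R_d)$.

The set $S=\{(\alpha,d):\alpha\in A_d\}$ is a semigroup. It generates $\mathbb Z^{D+1}$ as a group, because it contains $(0,1)$ and each $x_j$ is a quotient of two elements of $R$ of the same degree.

We use the approximation theorem of Kaveh and Khovanskii [KK, Theorem 1.6]. For a semigroup $S$ generating $\mathbb Z^{D+1}$, it says the following. If a closed pointed convex cone lies, apart from the origin, in the interior of the convex cone spanned by $S$, then all but finitely many of its lattice points belong to $S$.

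So Proposition 6 applies to $\Delta=\operatorname{conv}\bigcup_{d\ge1}A_d/d$. Since $A_d\subseteq d\Delta$ and $|A_d|=\dim R_d$, we have $\operatorname{vol}\Delta\ge\deg X/D!$. Therefore
$$\operatorname{py}(R_d)^2\ge(1-o(1))\,2^{D+1}\frac{\deg X}{D!}\,d^D=(2-o(1))\dim R_{2d}.$$
Together with (1), this proves Theorem A. ∎

## 5. Proof of Theorem B

**Lemma 7.** *Fix $J\ge2$ distinct partitions $\{S_j,S_j'\}$ of $\{1,\dots,2d\}$ into two $d$-element sets. Put $\tau=J^{-1/2}$ and $s=\lfloor(1-\tau)a^d\rfloor$. For each of the $2J$ sets $S$, let $W_S$ be the space of multilinear forms on $(\mathbb C^a)^S$ vanishing at $s$ points. If all the points are general, then $\dim W_S=a^d-s$ and*
$$\dim\sum_{j=1}^J W_{S_j}\otimes W_{S_j'}=(1-o(1))\,a^{2d}\qquad(a\to\infty).$$

The moment calculation below is of the type arising in $\varepsilon$-free independence; compare [CC]. The case of a single matrix $A_S$ is treated in [AHH].

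*Proof.* Product vectors span $(\mathbb C^a)^{\otimes S}$, so $s$ general points impose independent conditions. Where they do so, the dimension of the sum is lower semicontinuous in the Zariski topology. It therefore suffices to find one good choice for each $a$, and we choose at random.

Let $g_{S,i,\ell}\in\mathbb C^a$, for $1\le i\le s$ and $\ell\in S$, be independent complex Gaussian vectors with covariance $a^{-1}I$. On $(\mathbb C^a)^{\otimes2d}$, put
$$A_S=\sum_{i=1}^s\bigotimes_{\ell\in S}g_{S,i,\ell}\,g_{S,i,\ell}^*,$$
acting as the identity on the factors outside $S$. Let $P_S$ be the orthogonal projection onto $\ker A_S$. Take the complex conjugates of the tuples $(g_{S,i,\ell})_\ell$ as our points. Then $E_j=P_{S_j}P_{S_j'}$ is the orthogonal projection onto $W_{S_j}\otimes W_{S_j'}$. Write $\operatorname{tr}$ for the normalized trace.

*Step 1: moments.* Consider a word $S(1),\dots,S(m)$ in our sets, and regard $S(t)$ as the colour of position $t$. We claim that
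$$\lim_{a\to\infty}\mathbb E\operatorname{tr}(A_{S(1)}\cdots A_{S(m)})=\sum_\pi(1-\tau)^{|\pi|}.\tag{6}$$
Here $\pi$ ranges over the partitions of $\{1,\dots,m\}$ into monochromatic classes such that two classes with intersecting colours never cross.

Expand the product, and sort the terms by the partition $\pi$ recording which pairs $(S,i)$ coincide. Let $\pi_\ell$ consist of the classes whose colour contains $\ell$, and let $m_\ell$ be their total size. The number of terms belonging to $\pi$ is
$$(1+o(1))s^{|\pi|}=(1+o(1))(1-\tau)^{|\pi|}\prod_\ell a^{|\pi_\ell|}.$$
The expected trace of each term factors over $\ell$, and a factor with $m_\ell=0$ equals $1$. By Wick's formula, any other factor, multiplied by $a^{|\pi_\ell|}$, equals
$$\sum_\sigma a^{|\pi_\ell|+\#(\gamma\sigma^{-1})-m_\ell-1}.$$
Here $\sigma$ ranges over the permutations preserving every class of $\pi_\ell$, the permutation $\gamma$ is the increasing cycle on the $m_\ell$ positions, and $\#$ counts cycles.

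We have $|\pi_\ell|\le\#\sigma$ and $\#\sigma+\#(\gamma\sigma^{-1})\le m_\ell+1$. Equality holds in the second inequality exactly when the cycles of $\sigma$ are increasing and noncrossing [NS, Lecture 23]. So the sum tends to $1$ if $\pi_\ell$ is noncrossing, and to $0$ otherwise. This proves (6).

*Step 2: freeness.* Merging the classes of $\pi$ that are connected by crossings produces a noncrossing partition. Grouping the terms of (6) accordingly gives the free moment–cumulant formula. So the limiting free cumulants are the sums in (6) restricted to partitions that are connected by crossings.

Two of our colours are disjoint only if they are complementary. A cumulant therefore vanishes unless all its colours belong to a single pair $\{S_j,S_j'\}$. Vanishing of mixed cumulants implies freeness [NS, Lecture 11]. Hence the $J$ algebras generated by the pairs $(A_{S_j},A_{S_j'})$ are asymptotically free with respect to $\mathbb E\operatorname{tr}$.

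*Step 3: projections.* By (6), the limiting law of each $A_S$ is the free Poisson law of rate $1-\tau$. It has mass $\tau$ at $0$, and the rest is supported in a compact interval $I\subset(0,\infty)$.

Given $\eta>0$, choose a real polynomial $p$ with $p(0)=1$ and $|p|\le\eta$ on $I$. Almost surely $\operatorname{tr}P_S=1-s/a^d$, which tends to $\tau$. Thus, for every $l\ge1$,
$$\lim_{a\to\infty}\mathbb E\operatorname{tr}\big(p(A_S)-P_S\big)^{2l}
=\lim_{a\to\infty}\mathbb E\operatorname{tr}p(A_S)^{2l}-\tau\le\eta^{2l}.$$
By Hölder's inequality, replacing each $P_S$ by $p(A_S)$ changes any fixed joint moment by $O(\eta)$ in the limit. Letting $\eta\to0$, Step 2 shows that $E_1,\dots,E_J$ are asymptotically free projections of limiting trace $\tau^2=1/J$.

Free projections $e,f$ satisfy $\operatorname{tr}(e\vee f)=\min(1,\operatorname{tr}e+\operatorname{tr}f)$; see [VDN, §3.6]. So $J$ free projections of trace $1/J$ have join $1$, and the law of their sum has no atom at $0$. The expected spectral measures of $\sum_jE_j$ are supported in $[0,J]$ and converge weakly to this law. Since $\{0\}$ is closed,
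$$\mathbb E\dim\ker\sum_jE_j=o(a^{2d}).$$
This kernel is the orthogonal complement of $\sum_jW_{S_j}\otimes W_{S_j'}$. ∎

*Proof of Theorem B.* Put $d=\sum_i d_i$. The case $d=1$ is the diagonalization of quadratic forms, so assume $d\ge2$. Then
$$J:=\frac12\prod_i\binom{2d_i}{d_i}\ge2,\qquad(\dim V)^2\sim2J\dim V^2.$$
Let $\tau$ and $s$ be as in Lemma 7. Fix $\varepsilon>0$, and then fix a sufficiently large $a$.

Setting variables to zero shows that $\operatorname{py}(V)$ is nondecreasing in each $n_i$. We may therefore assume that $n_i=aq_i$. Divide the $i$-th family of variables into $q_i$ groups of size $a$. Call a set $S$ of groups *admissible* if it contains exactly $d_i$ groups from the $i$-th family, for every $i$.

For each admissible $S$, choose $s$ general real points supported on the groups in $S$. Let $W_S\subseteq V$ consist of the forms that are multilinear in these groups and vanish at these points. Put $W=\bigoplus_SW_S$.

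The space $W$ consists exactly of the forms in $V$ that vanish at all chosen points and at all real points supported on fewer than $d$ groups. Finitely many of these evaluations cut out $W$, and the sum of their squares lies in $H(V)$. By Lemma 1(b), $\operatorname{py}(W)\le\operatorname{py}(V)$.

As $\min n_i\to\infty$,
$$k:=\dim W=(a^d-s)\prod_i\binom{q_i}{d_i}\sim(1-s/a^d)\dim V.$$
Since $a$ is large, it follows that
$$(1-o(1))\dim V^2\le\frac{k^2}{2}\le(1+\varepsilon+o(1))\dim V^2.$$

Now take a set of $2d$ groups containing $2d_i$ groups from the $i$-th family, for every $i$. It has exactly $J$ partitions into two admissible sets. By Lemma 7, the corresponding products $W_SW_{S'}$ span a space of dimension at least $(1-\varepsilon)a^{2d}$. This holds simultaneously for all such sets, because finitely many nonempty Zariski open conditions on the points have a common real solution.

Different sets of groups involve disjoint sets of monomials. Therefore
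$$\dim W^2\ge(1-\varepsilon)a^{2d}\prod_i\binom{q_i}{2d_i}=(1-\varepsilon-o(1))\dim V^2.$$
So $H(W)$ has codimension at most $(2\varepsilon+o(1))\dim V^2$ in the space of quadratic forms on $W$. Lemma 1(d) gives
$$\operatorname{py}(V)\ge\big(1-\sqrt{2\varepsilon}-o(1)\big)\sqrt{2\dim V^2}.$$
Since $\varepsilon$ is arbitrary, this and (1) prove Theorem B. ∎
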